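\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\dbl}{\langle2\rangle}

\title{A quasiregularly elliptic manifold which is not BLD-elliptic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every sufficiently large dimension $n$ we construct a closed manifold which receives a non-constant quasiregular map from $\R^n$, but no map of bounded length distortion. This disproves a conjecture of Pankka. The manifold is obtained from $\T^5\times S^{n-5}$ by knot surgery, and the two kinds of ellipticity are distinguished by the homology of its universal cover.
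\end{abstract}

\maketitle

\section{Introduction}

In this article we show that quasiregular ellipticity and BLD-ellipticity are different properties of closed manifolds.

Let $M$ be a closed, connected and oriented Riemannian $n$-manifold. A continuous map $f\colon\R^n\to M$ of class $W^{1,n}_{\rm loc}$ is \emph{quasiregular} if $|Df|^n\le KJ_f$ almost everywhere, for some $K$. It has \emph{bounded length distortion} (BLD) if it is open and discrete and changes the lengths of paths by a bounded factor. We say that $M$ is \emph{quasiregularly elliptic}, or \emph{BLD-elliptic}, if a non-constant map of the corresponding kind exists. The second property implies the first.

The two theories have developed in parallel. Bonk and Heinonen \cite{BH} bounded the cohomology of quasiregularly elliptic manifolds, Prywes \cite{Pr} found the sharp bound, and Heikkil\"a and Pankka \cite{HP} embedded the cohomology algebra into $\bigwedge^*\R^n$. Pankka and Soultanis \cite{PS} bounded the homology of BLD-elliptic metric spaces. The fundamental group is virtually abelian, by Le Donne and Pankka \cite{LP} in the BLD case and by Manin and Prywes \cite{MP} in the quasiregular case. Pankka conjectured that every closed quasiregularly elliptic manifold is BLD-elliptic; see \cite[Sections 1.1 and 1.5]{MP}. This holds in dimensions two and three, and for all the examples listed in \cite{MP}, because these are branched covered by tori.

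\begin{theorem}\label{main}
For every sufficiently large $n$ there is a closed $n$-manifold with fundamental group $\Z^5$ which is quasiregularly elliptic but not BLD-elliptic.
\end{theorem}

We have not tried to estimate the dimension threshold, and the conjecture remains open in small dimensions.

\subsection*{Homology of the universal cover}
Theorem \ref{main} is an immediate consequence of the next two statements. The first is the easy half. Its proof uses the push-forward of functions, as in \cite{PS}, and the Federer--Fleming deformation \cite{FF}.

\begin{theorem}\label{obstruction}
If $M$ is a closed BLD-elliptic $n$-manifold with $\pi_1(M)=\Z^k$, $1\le k<n$, then $H_j(\widetilde M;\R)=0$ for $j>n-k$.
\end{theorem}

\begin{theorem}\label{example}
For every sufficiently large $n$ there is a closed quasiregularly elliptic $n$-manifold $M$ with $\pi_1(M)=\Z^5$ and $\dim H_{n-4}(\widetilde M;\R)=\infty$.
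\end{theorem}

\subsection*{The construction}
The manifold $M$ agrees with $\T^5\times S^{n-5}$ outside a neighborhood of a circle. Each time a map wraps around the sphere factor it creates an error, which is essentially a Whitehead product $[\alpha,\beta]$. A deck transformation doubles $\alpha$, so $2^i$ errors can be stored as a single one, with $\alpha$ displaced by the distance $i$. We carry the errors to infinity along trees and store them in this way. Manin and Young \cite{MY} use a similar transport of errors to construct Lipschitz maps of positive asymptotic degree; see also \cite{BGM}.

Storage requires the $\R^5$-component of the lifted map to be almost constant on sets of codimension two. This is what Theorem \ref{obstruction} forbids for BLD-maps. For quasiregular maps we achieve it on \emph{plateaus}, where the derivative is much smaller than in the surrounding region. Related phenomena occur in the examples of Martio \cite{Ma} and Cs\"ornyei \cite{Cs}, and in the Picard constructions of Rickman and of Drasin and Pankka \cite{DP}. Each plateau creates new errors and hence new plateaus. The distortion stays bounded because every plateau is preceded by a logarithmically slow deformation to a standard model.

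This produces a map whose degree is positive only on average. We then cancel its negative sheets. That step builds on the classical methods of Alexander, Hopf and Hurwitz; for branched covers in dimension three see \cite{BE,Ed}, and for a different method in all dimensions see \cite{PW}.

\medskip\noindent
Section \ref{s:prelim} contains preliminaries. We construct $M$ in Section \ref{s:manifold} and prove Theorem \ref{obstruction} in Section \ref{s:obstruction}. Section \ref{s:cancel} gives a criterion for quasiregular ellipticity. The plateaus are built in Section \ref{s:local} and assembled in Section \ref{s:global}, and Theorem \ref{example} is proved in Section \ref{s:proof}.

\section{Preliminaries}\label{s:prelim}

We write $m=n-k$. Outside Section \ref{s:obstruction}, $k=5$ and $n$ is large. Differential forms and their exterior derivatives are locally bounded, so they can be pulled back by Lipschitz maps \cite{Wh}. For piecewise linear (PL) topology we refer to \cite{RS}.

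\subsection{Pairs and weights}
A \emph{pair} $(H,\theta)$ consists of a locally Lipschitz map $H$ from a domain in $\R^n$ to $\R^k$ and an $(m-1)$-form $\theta$. Put $dH=dH_1\wedge\dots\wedge dH_k$. The \emph{Jacobian}, \emph{weight} and \emph{distortion} of the pair are given by
\[
dH\wedge d\theta=J\,dx,\qquad w=\max\{|DH|,|d\theta|^{1/m}\},\qquad \kappa=w^n/J .
\]
A bound on $\kappa$ includes the requirement $J>0$. Here $|DH|$ is the operator norm and $|d\theta|$ the Euclidean norm. Write $x=(x',x_m,\Phi)\in\R^{m-1}\times\R\times\R^k$. The \emph{standard pair} of weight $\mu$ is
\[
H^\mu=\mu\Phi,\qquad \theta^\mu=\pm\mu^m x_m\,dx',
\]
with the sign for which $J=\mu^n$ when $\mu$ is constant.

A function $w\ge c>0$ on $\R^n$ is \emph{temperate} if
\begin{equation}\label{temperate}
w(x_2)\le Cw(x_1)\bigl(1+w(x_1)|x_1-x_2|\bigr)^C\qquad (x_1,x_2\in\R^n).
\end{equation}
Then $w$ is comparable to a constant on each ball $B(x,1/w(x))$, and we may take it to be continuous. The space $X=(\R^n,w|dx|)$ has a triangulation of bounded geometry, obtained from dyadic cubes of side comparable to $1/w$. Balls of radius $r\ge1$ in $X$ have volume at most $Cr^C$: apply \eqref{temperate} at a point of the ball where $w$ is nearly minimal.

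\subsection{Finite type and handles}
A collection of PL data on a complex of bounded valence has \emph{finite type} if, for every $r$, only finitely many configurations occur in combinatorial balls of radius $r$. Configurations are identified if they differ by specified symmetries of the target. Operations which are supported in balls of bounded radius can be performed in finitely many rounds, the operations of one round being far apart. If we make one choice for each configuration, finite type is preserved. In particular, all Lipschitz and nondegeneracy constants remain uniform.

To \emph{attach a handle} to an oriented PL manifold is to remove the interiors of two disjoint balls and glue their boundaries by an orientation reversing homeomorphism. Suppose that handles are attached successively, the balls having disjoint interiors. A path which avoids all the open balls and joins corresponding boundary points of one pair becomes a loop, called a \emph{handle loop}.

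\begin{lemma}\label{handles}
Attach a finite type family of handles to an $n$-manifold $X$, and choose for each a handle loop of bounded length. Perform surgery, with any framings, along loops which are joined to these by homotopies of bounded size. The result is homeomorphic to $X$ by a PL homeomorphism of finite type and bounded displacement.
\end{lemma}

\begin{proof}
Homotopic loops are isotopic. A loop for the last handle can be made to meet the glued sphere once, transversally. The surgery therefore cancels this handle, and the resulting homeomorphism is the identity outside a regular neighborhood of the two balls and the path. This neighborhood is a ball, so the other loops can be pushed off it and remain handle loops. Continue through the rounds in reverse order.
\end{proof}

\begin{lemma}\label{surgery}
Let $\mathsf q\colon S^1\times D^{n-1}\to D^n$ be the quotient by the involution which reflects $S^1$ and one coordinate of $D^{n-1}$. After surgery along $S^1\times\{0\}$, the boundary values of $\mathsf q$ extend to an orientation preserving PL branched cover $D^2\times S^{n-2}\to D^n$.
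\end{lemma}

\begin{proof}
The involution extends to $S^n=(S^1\times D^{n-1})\cup(D^2\times S^{n-2})$ as the reflection in two coordinates, with quotient $S^n$. The image of the first piece is a ball, and hence so is the image of the second. Identify these balls relative to their common boundary, and reverse the orientation of the second piece.
\end{proof}

\section{The manifold}\label{s:manifold}

\subsection{Knot surgery}
Attach a trivial $3$-handle to $S^1\times D^{n-1}$, and let $\alpha$ be the resulting $3$-sphere. Attach a $4$-handle along $(t-2)\alpha$, where $t$ generates the fundamental group. The result $V$ is homotopy equivalent to
\[
\K_\alpha=(S^1\vee S^3)\cup_{(t-2)\alpha}e^4 .
\]
Put $b=n-4$. The double of $V$ has one handle of each index $0,1,3,4,b,b+1,n-1,n$. Let $W$ be the union of the handles of index at most $b+1$, so that $\partial W=S^1\times S^{n-2}$.

The folding map retracts $W$ onto $V$. Hence the $b$-cell is attached trivially, and gives a sphere $\beta$ which we choose in the kernel of the retraction. The $(b+1)$-cell is attached by an element of $\pi_b(V\vee S^b)=\pi_b(V)\oplus\Z[t^{\pm1}]\beta$. Its first component vanishes because of the retraction. By duality the second is $(t^{-1}-2)\beta$, up to a unit. Thus
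\[
W\simeq\K_\alpha\cup_{S^1}\K_\beta,\qquad \K_\beta=(S^1\vee S^b)\cup_{(t^{-1}-2)\beta}e^{b+1}.
\]

Glue $W$ to $\T^k\times D^m$ along a copy of $S^1\times D^{n-2}$ in each boundary, where $S^1$ is the first factor of $\T^k$. The resulting manifold $M_-$ has boundary $\T^k\times S^{m-1}$. Set
\[
M=M_-\cup(\T^k\times D^m),\qquad Y=\widetilde M .
\]
This is a high-dimensional form of the knot surgery of \cite{FS}. We have $\pi_1(M)=\Z^k$. Up to homotopy, $\widetilde M_-$ is $\R^k$ with a copy of $\widetilde W$ attached along each line of an infinite family, and $H_b(\widetilde W)=\Z[1/2]$. Since $H_*(Y,\widetilde M_-)$ is concentrated in degree $m=b-1$,
\begin{equation}\label{infinite}
\dim H_{n-4}(Y;\R)=\infty .
\end{equation}

Let $\varpi$ be the $m$-form on $M$ obtained by pulling back a compactly supported form of integral one on $D^m$ to the added copy of $\T^k\times D^m$. Let $p\colon M\to\T^k$ be a smooth extension of the projection of that copy, and denote its lift $Y\to\R^k$ also by $p$. Orient $M$ so that $\int dp\wedge\varpi>0$. Fix a torus $\T^k\times\{z_0\}\subset\partial M_-$, and identify its lift with $\R^k\subset Y$.

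\subsection{Storing multiples of the boundary map}
Attach $\K_\beta$ to the first circle of $\T^k$, and join this circle to that of $\K_\alpha$ by a cylinder $S^1\times[0,3]$. Call the resulting complex $\K$. There is a Lipschitz homotopy equivalence $g\colon\K\to M_-$ which is the identity on $\T^k$ and collapses the cylinder to the circle. Let $s\colon\K\to\K$ be the Dehn twist in $S^1\times[1,2]$, in the direction for which $s_*\alpha=t\alpha=2\alpha$. The lift of $s$ which fixes $\R^k$ translates the copies of $\widetilde\K_\alpha$ by a unit vector $\mathbf e$.

Let $\mathcal S=\Map(\T^k,\K)$, based at the inclusion. View $S^{m-1}$ as $(\R/\Z)\times D^{m-2}$ with the boundary and $\{0\}\times D^{m-2}$ collapsed, and let $\dbl(F,z)=(2F,z)$.

\begin{lemma}\label{omega}
There is a based map $\omega\colon S^{m-1}\to\mathcal S$ with $s\circ\omega\simeq\omega\circ\dbl$, such that $g\circ\omega$ extends to a map $D^m\to\Map(\T^k,M)$ over which $\varpi$ has non-zero integral.
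\end{lemma}

\begin{proof}
The inclusion of $\partial M_-$ defines a class in $\pi_{m-1}(\mathcal S)$ which has such an extension. Let $\K_1\subset\K$ be the union of $\K_\alpha$, $\K_\beta$ and the cylinder. Our class is obtained from the class $\omega_1\in\pi_{n-2}(\Map(S^1,\K_1))$ of $\partial W$, by extending trivially outside $S^1\times D^{n-2}$. This extension is a homomorphism which commutes with $s_*$. It therefore suffices to show that $s_*\omega_1-2\omega_1$ has finite order, and to pass to a multiple.

Rationally $\widetilde\K_1$ is $S^3\vee S^b$. By the Hilton--Milnor theorem, $\pi_{n-1}(\K_1)\otimes\Q=0$ and $\pi_{n-2}(\K_1)\otimes\Q=\Q[\alpha,\beta]$. The map $s_*$ doubles $[\alpha,\beta]$. The claim follows from the exact sequence $\pi_{n-1}(\K_1)\to\pi_{n-2}(\Map(S^1,\K_1))\to\pi_{n-2}(\K_1)$.
\end{proof}

Fix three disjoint $(m-2)$-discs in $\partial D^{m-1}$, called \emph{ports}. Two are oriented as incoming and one as outgoing. The following maps will be placed on the edges, vertices and tips of a tree.

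\begin{lemma}\label{families}
There are maps
\begin{gather*}
\Omega_e\colon\R\times D^{m-2}\times[0,\infty)\to\mathcal S,\qquad
\Omega_v\colon\R^2\times D^{m-1}\times[0,\infty)\to\mathcal S,\\
\Omega_c\colon(\R/\Z)\times D^{m-1}\to\Map(\T^k,M)
\end{gather*}
with the following properties.
\begin{enumerate}
\item On the three ports, $\Omega_v(F',F'',\cdot,h)$ equals $\Omega_e(F,\cdot,h)$ with $F=F'$, $F''$ and $F'+F''$, respectively. On the outgoing port, $\Omega_c(F,\cdot)=g\circ\Omega_e(F,\cdot,0)$. All three maps equal the base point on the rest of the boundary, and whenever their $F$-variables all vanish.
\item For an integer $i$ and $i\le h\le i+1$, the maps $\Omega_e$ and $\Omega_v$ are $s^i$ composed with fixed Lipschitz functions of $(2^{-i-1}F\bmod1,\,z,\,h-i)$ and the point of $\T^k$. The map $\Omega_c$ is Lipschitz.
\item On $\T^k\times(\R/\Z)\times D^{m-1}$ we have $\Omega_c^*\varpi=q\,dF\wedge\mathsf b+d\xi$. Here $q\ne0$, $\mathsf b$ is a compactly supported form of integral one on $D^{m-1}$, and $\xi$ vanishes on the boundary and on $\{F=0\}$.
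\end{enumerate}
\end{lemma}

\begin{proof}
We first seek a map $j\colon(\R/\Z)^2\times D^{m-1}\to S^{m-1}$ with values $(F',z)$, $(F'',z)$ and $(F'+F'',z)$ on the ports, constant on the rest of the boundary and over the origin. Over the two $1$-cells of the torus the obstructions are degrees, and they vanish. Over the $2$-cell the obstruction lies in $\pi_m(S^{m-1})=\Z/2$, and it is killed by composing with $\dbl$.

Next we seek a homotopy from $j(2F',2F'',z)$ to $\dbl\circ j$, stationary on the boundary and over the origin. The two successive obstructions have coefficients in $\pi_m(S^{m-1})$ and $\pi_{m+1}(S^{m-1})$, both of order two. Two more compositions with $\dbl$ kill them. The values on the ports are now of the form $(8F,z)$.

Combining this homotopy with Lemma \ref{omega} gives a Lipschitz homotopy $\eta_u$ from $\omega\circ j(2F',2F'',z)$ to $s\circ\omega\circ j$. For $i\le h\le i+1$ put
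\[
\Omega_v(F',F'',z,h)=s^i\circ\eta_{h-i}(2^{-i-1}F',2^{-i-1}F'',z),
\]
and define $\Omega_e$ by restriction to a port. Define $\Omega_c$ from the extension in Lemma \ref{omega}. Property (3) holds because the relevant relative cohomology group is one-dimensional.
\end{proof}

\section{Homology of BLD-elliptic manifolds}\label{s:obstruction}

\begin{proof}[Proof of Theorem \ref{obstruction}]
Let $f\colon\R^n\to Y=\widetilde M$ be an $L$-BLD-map, and let $f_\#\chi(y)=\sum_{f(x)=y}i_f(x)\chi(x)$, where $i_f$ is the local index. Lifting paths with multiplicity \cite[Section II.3]{Ri} gives
\[
f_\#1_{B(x,r)}(y)\le f_\#1_{B(x,r+Ld(y,y'))}(y').
\]
Integrate over $y'\in B(y,r)$, a ball of volume comparable to $r^k$. This yields $f_\#1_{B(x,r)}\lesssim r^m$ for $r\ge1$.

Suppose that $H_j(Y;\R)\ne0$ for some $j>m$. Choose a closed $j$-form $\eta$ and a compactly supported closed form $\upsilon$ with $\int\eta\wedge\upsilon=1$. Let $S$ be a union of unit cubes forming a bounded neighborhood of $f^{-1}(\spt\upsilon)$. Every point of $S$ is at bounded distance from the preimage of one fixed point. Hence $S\cap B(x,r)$ is covered by $O(r^m)$ unit balls.

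We deform $S$ into the $m$-skeleton of a cubical grid of large fixed side $r$. Put $u=m+1/2$. Suppose that, in a face of dimension greater than $m$, the current image is covered by balls $B(x_i,\rho_i)$ with $\rho_i\ge1$ and $\sum\rho_i^u\lesssim r^m$. By averaging, the middle of the face contains a point $c$ with $\sum(\rho_ir/|c-x_i|)^u\lesssim r^m$. For large $r$ this forces $|c-x_i|\gg\rho_i$. Radial projection from $c$ is thus uniformly Lipschitz on the image, and it preserves the form of the covering estimate.

We obtain a Lipschitz homotopy of $S$, of bounded displacement, ending in an $m$-dimensional complex. Its composition with $f$ has relatively compact image. Since $j>m$, it follows that $f^*\eta=d\xi$ on $S$ with $\xi$ bounded.

Let $\chi$ be a $(1/R)$-Lipschitz cut-off function between $B(0,R)$ and $B(0,2R)$. Then
\[
\int_Y(f_\#\chi)\,\eta\wedge\upsilon=\pm\int d\chi\wedge\xi\wedge f^*\upsilon=O(R^{m-1}).
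\]
By path lifting, $f_\#\chi$ has Lipschitz constant $O(R^{m-1})$; compare \cite[Lemma 4.1]{PS}. Thus $f_\#\chi=O(R^{m-1})$ on a fundamental domain. The constants do not change if $f$ is composed with a deck transformation, so this bound holds on all of $Y$. Therefore $R^n\lesssim\int_Yf_\#\chi\lesssim R^kR^{m-1}$, which is false for large $R$.
\end{proof}

\section{Cancellation of negative sheets}\label{s:cancel}

We return to the manifold of Section \ref{s:manifold}. In this section distances and norms in the domain refer to $X$, and finite type is understood modulo deck transformations of $Y$.

\begin{theorem}\label{criterion}
Let $w$ be temperate and $X=(\R^n,w|dx|)$. Let $(H,\theta)$ be a pair with weight $O(w)$ and Jacobian $J\gtrsim w^n$. Suppose that $f\colon X\to Y$ is Lipschitz, that $p\circ f-H$ is bounded, and that
\[
f^*\varpi=q\,d\theta+d\xi
\]
with $q>0$ and $\xi$ bounded. Then $M$ is quasiregularly elliptic.
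\end{theorem}

\begin{proof}
After a bounded homotopy, which preserves the hypotheses, we may assume that $f$ is a nondegenerate simplicial map of finite type.

\smallskip\noindent\emph{Step 1: Counting.}
For $y\in Y$ let $\mathcal F=\{|H-p(y)|\le R_0\}$, where $R_0$ is large and fixed. Let $V(U)$ be the number of simplices which meet $U\cap\mathcal F$. Let $\partial_CU$ be the set of points within distance $C$ of both $U$ and its complement.

The vector field dual to $dH_2\wedge\dots\wedge dH_k\wedge d\theta$ is bounded and divergence free. By the superposition principle \cite{Am}, almost every point lies on an integral curve along which $H_1$ changes at a definite rate and the other components are constant. The same applies to each component. So every point of $\mathcal F$ is at bounded distance from a ball of fixed radius on which $|H-p(y)|\le1$.

Let $\varphi\ge0$ be a bump function on $\R^k$ which equals one on the unit ball. The form $\varphi(H-p(y))\,dH\wedge d\theta$ is non-negative and has a primitive supported in $\mathcal F$. By Stokes' theorem, a point of $\mathcal F$ cannot be surrounded by a wide annulus disjoint from $\mathcal F$. Hence
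\begin{equation}\label{linear}
V(B(x,r))\gtrsim r\qquad(x\in\mathcal F,\ r\ge1).
\end{equation}

The pull-back of $\varphi(p-p(y))\,dp\wedge\varpi$ differs from $q\varphi(H-p(y))\,dH\wedge d\theta$ by the derivative of a bounded form supported in $\mathcal F$. Test this identity against $\chi=(1-\dist(\cdot,U))_+$, with $U$ bounded. The signed push-forward of $\chi$ is continuous, and its oscillation near $y$ is $O(V(\partial_CU))$. For generic $y$ we obtain
\begin{equation}\label{count}
\sum_{x\in f^{-1}(y)\cap U}\operatorname{sign}J_f(x)\ \ge\ cV(U)-CV(\partial_CU).
\end{equation}

Call a set, with multiplicities, \emph{$N$-sparse} if it has at most $N$ points in every ball of radius $\rho$. Below, $N$ depends only on $n$ and on the valence of our triangulation, and $\rho$ is chosen large in terms of $N$ and $c$.

\smallskip\noindent\textbf{Claim.} \emph{Let $S_0,S\subset\mathcal F$ be $N$-sparse. Suppose that a set $\mathcal A$ satisfies}
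\[
\#(\mathcal A\cap U)\ge cV(U)-\#(S_0\cap U)-C'V(\partial_{C'}U)
\]
\emph{for all bounded $U$. Then $S$ injects into $\mathcal A$, with displacement bounded in terms of $C'$ and $\rho$.}

\smallskip
Let $U_r$ be the $r$-neighborhood of a finite set $S'\subset S$. Since $V(U_r)\le Cr^CV(U_1)$, there is a radius $r$, bounded independently of $S'$, with $C'V(\partial_{C'+\rho}U_r)\le cV(U_r)/4$. By \eqref{linear}, an $N$-sparse subset of $\mathcal F$ has at most $CN\rho^{-1}V(U_{r+\rho})\le cV(U_r)/4$ points in $U_r$. Thus $\#(\mathcal A\cap U_r)\ge\#S'$, and Hall's marriage theorem proves the claim.

\smallskip\noindent\emph{Step 2: General position.}
Let $\lambda_v$ be the barycentric coordinate of a vertex $v$. In a chart of $Y$ we may add to $f$ the product of $\lambda_v$ and a small vector. Each simplex remains embedded, with the same orientation.

Consider $n+1$ vertices with disjoint stars in a ball of radius $10\rho$. Successive generic perturbations arrange that the images of the compact sets $X^{(n-1)}\cap\{\lambda_v\ge1/(n+1)\}$ have no common point. This property survives smaller perturbations, so we can treat all such tuples in finitely many rounds. Afterwards, for every $y$, the set $f^{-1}(y)\cap X^{(n-1)}$ is $N_0$-sparse, with $N_0$ depending only on $n$ and the valence. Inequality \eqref{count} still holds with the same $c$.

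\smallskip\noindent\emph{Step 3: Cancellation.}
We subdivide the negative $n$-simplices into balls called \emph{bricks}. For each brick we find a \emph{partner}: a ball at bounded distance, in the interior of a positive simplex, with the same image. The partners will be pairwise disjoint.

Divide the negative simplices into finitely many $1$-sparse classes, such that the simplices of one class are mapped identically up to deck transformations. Treat the classes in turn. Call a point \emph{available} if it lies in an open positive simplex and in no partner chosen for an earlier class. By finite type, every $y$ has a neighborhood over which all available points of $f^{-1}(y)$ extend to available sheets.

Subdivide the simplices of the current class in a common way, with valence bounded in terms of $n$, so finely that each brick lies over such a neighborhood. Put the interior part of the $(n-1)$-skeleton of this subdivision in general position with respect to the earlier classes. Then every $y$ lies under the interior skeleta of at most $n$ classes.

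Now treat the bricks of the common subdivision in turn, and let $y$ be the point associated with the current one. Let $\mathcal A$ consist of the available points over $y$ whose sheets over this brick miss the partners already chosen in this class. We check the hypothesis of the claim.

By Step 2, up to a sparse error, \eqref{count} bounds the number of open positive simplices over $y$ minus the number of closed negative ones. A negative simplex of an earlier class has used at most one point over $y$, unless its own point over $y$ lies in the skeleton of its bricks. These exceptional simplices form a sparse set, and each has used boundedly many points. Each simplex of the current class has blocked boundedly many sheets. These sparseness bounds depend only on $n$ and the valence. The distances to earlier partners affect only $C'$. The claim therefore supplies distinct partners for all copies of the current brick.

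Remove the interiors of all bricks and partners, and glue each brick boundary to that of its partner by means of $f$. This attaches handles to $X$. On the resulting manifold $X'$ we obtain a nondegenerate, orientation preserving PL map $f'\colon X'\to Y$ of finite type. It is a covering off the $(n-2)$-skeleton of an invariant triangulation of $Y$, and it has the form $z^e\times\mathrm{id}$ over the open $(n-2)$-faces.

\smallskip\noindent\emph{Step 4: Removing the handles.}
Let $\gamma$ be a handle loop in general position. Then $f'\circ\gamma$ bounds an embedded disc $\Delta$ of bounded size, which meets the branch values transversally in finitely many points. Label the sheet of $\gamma$ by $1$. The monodromy along $\partial\Delta$ fixes $1$.

If two sheets belong to the same cycle at a branch point, we can \emph{split off} a simple branch point which transposes them and has a new branch value. Indeed, take a branched cover of the $2$-disc with this factorization of the cycle and with boundary values $z^e$. It is joined to $z^e$ by coning. Perform this homotopy along the radius of the remaining $n-2$ directions. Only a small ball in $X'$ is affected.

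Write each cycle through $1$ over $\Delta$ as the product of a transposition $(1\,i)$ and a permutation fixing $1$, and split off these transpositions. By changing the system of arcs in $\Delta$, move them to the left of all other factors. They still involve $1$. The Hurwitz move $(1\,i)(1\,j)=(1\,j)(i\,j)$, $i\ne j$, reduces their number. We end with $e$ equal transpositions, say $(1\,2)$, followed by permutations fixing $1$. Replace $\Delta$ by a subdisc containing just these $e$ branch values. The lift of its boundary at $1$ is homotopic to $\gamma$. The number $e$ is even, and it is positive because $\gamma$ is essential.

Suppose that $e\ge4$. By \eqref{linear} and \eqref{count}, a path of bounded length joins sheet $1$ to a third sheet. The projection of this path is a bounded product of meridians of the branch values, one of which does not preserve $\{1,2\}$. By splitting, and conjugating with $(1\,2)$ if necessary, we obtain a meridian with monodromy $(2\,3)$. Extend $\Delta$ by a thin strip to include it. A pair of equal transpositions can be conjugated by an adjacent factor through Hurwitz moves. We may thus pass to the factorization
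\[
(1\,2)^{e-2}\,(1\,3)(1\,3)\,(2\,3),
\]
and reduce the number of factors involving $1$ again. After boundedly many repetitions, $e=2$.

The component over $\Delta$ is now an annulus whose core is homotopic to $\gamma$. Near this annulus $f'$ is the map $\mathsf q$ of Lemma \ref{surgery}, so the surgery can be carried out while keeping a branched cover. All these modifications have bounded size, and they do not change the number of preimages of a generic point in the affected region. We therefore treat all handles in finitely many rounds.

By Lemma \ref{handles} we obtain a nondegenerate, orientation preserving PL map $X\to Y$ of finite type. In Euclidean terms its derivative is $O(w)$ and its Jacobian is at least $cw^n$. Its projection to $M$ is quasiregular.
\end{proof}

\section{Local modifications of pairs}\label{s:local}

We work in a flat manifold with global coordinates $x$, given by an immersion into $\R^n$. Write $\nu=(x_{k+4},\dots,x_n)$ and $\Pi=\{\nu=0\}$. Let $\Gamma\subset\Pi$ be closed. All choices in this section are made by fixed rules which depend only on nearby data; the rounds are defined by periodic colorings of dyadic cubes.

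\subsection{Plateaus}
Fix a large integer $N$, and let $\delta$ and $a$ be positive functions near $\Gamma$. We say that they \emph{vary slowly} if the derivatives of $\log\delta$ and $\log a$ of order $j=1,2,3$ are bounded by a sufficiently small multiple of $\delta^{-j}$.

Let $\mathcal D$ be a triangulation obtained from dyadic cubes of side comparable to $\delta/N$. Let $\tau$ be the function, affine on the barycentric subdivision of $\mathcal D$, which vanishes at the barycenters of the faces of dimension at least two lying within $2\delta$ of $\Gamma$, and equals one at all other vertices. Near $\Gamma$, the set $\{\tau=1\}$ is the $1$-skeleton of $\mathcal D$, and $\{\tau=0\}$ is the dual skeleton of codimension two.

\begin{proposition}\label{plateau}
There are constants $L$, $C_1$ and $K_1$, depending only on $n$ and $N$, with the following property. Let $\delta$ and $a$ vary slowly, with $a$ large. Put $\mu=a/\delta$, $\tau_*=a^{-1/L}$ and $\hat\tau=\max\{\tau,\tau_*\}$. Then there are a pair $(H,\theta)$ on $\{\dist(\cdot,\Gamma)\le2C_1\delta\}$ and a closed set $\Sigma$ such that, with $\sigma=\dist(\cdot,\Sigma)$,
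\begin{enumerate}
\item $\Sigma$ lies within $C_1\delta$ of $\Gamma$, and $(H,\theta)=(H^\mu,\theta^\mu)$ beyond this distance;
\item $\kappa\le K_1$, $w\approx\mu\hat\tau^{L-1}$, $|H|\lesssim a\hat\tau^L$ and $\sigma\lesssim\delta\hat\tau$;
\item off $\Sigma$, $\sigma|D^2H|\lesssim w$ and $\sigma^{-1}|\theta|+|D\theta|+\sigma|D^2\theta|\lesssim w^m$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: A map with negative simplices.}
Put $\varrho=\delta\hat\tau$. Triangulate using dyadic cubes of side comparable to $c\varrho$, with $c$ small. Move the vertices slightly, by a finite type rule, so that $\Phi$ is injective on every $k$-face. A vertex is \emph{inner} if it lies within $4\delta$ of $\Gamma$, and \emph{outer} otherwise. Its \emph{generation} is $j=\lfloor-\log_2\hat\tau\rfloor$, and we put $a_j=2^{-Lj}a$. The generations of adjacent vertices differ by at most one.

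Choose a well separated net of inner simplices, each lying well inside one generation, and call them \emph{reservoirs}. Every point lies on a segment along which $\tau$ increases affinely to one. Hence we can join each simplex of generation $j\ge3$ to a reservoir of generation $j-2$ by a chain of boundedly many simplices. The chain stays in generations at least $j-2$, and avoids the stars of the other reservoirs of generation $j-2$.

Define a PL map $(H,G)$ into $\R^k\times\R^m$, with $G=(x',G_m)$, by the following vertex values.
\begin{itemize}
\item At outer vertices, $H=\mu\Phi$ and $G_m=\mu^mx_m$.
\item On a reservoir of generation $j$, use the same formulas with $a_j/\varrho$ in place of $\mu$ and with the origin at its barycenter.
\item At the other inner vertices, take $|G_m|\le a_j^m\varrho^{1-m}$, and take $H$ so small that it lies well inside the $H$-image of each nearby reservoir of generation $j$.
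\end{itemize}
Round the parameters $a$ and $\mu$ to powers of a fixed root of $2$ close to one, and $\varrho$ to a power of $2$. Make the values generic by a finite type rule. The map is then nondegenerate, and it has finite type modulo translations and rescalings of $x'$, $H$ and $G_m$. Its \emph{flux} is the form $dG=dG_1\wedge\dots\wedge dG_m$. Orientations are chosen so that the standard map is positive. Reservoirs and simplices with only outer vertices are then positive.

\smallskip\noindent\emph{Step 2: Cancellation.}
Let $\Delta$ be a negative simplex of generation $j\ge3$, and let $\mathcal R$ be its reservoir. The $H$-image of $\Delta$ has size $O(a_{j-1})$, and its $G$-image lies in a box of volume $O(a_{j-1}^m)$. The image of $\mathcal R$ contains the product of a ball of radius $c'a_{j-2}$ about the origin and a box of volume $c'a_{j-2}^m$. These constants, and the number of simplices assigned to $\mathcal R$, do not depend on $L$.

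Fix $L$ large. After volume preserving affine changes of $G$, the images of the simplices assigned to $\mathcal R$ fit disjointly into a small part of the image of $\mathcal R$. Remove $\Delta$ and the corresponding ball in $\mathcal R$, and glue their boundaries.

For the remaining negative simplices, use as a reservoir the region where $C\delta\le x_m\le2C\delta$ and the other $\nu$-coordinates are at most $C\delta$ in size. If $C$ is large, this region consists of outer simplices and has room for all of them.

We have attached handles. On the new manifold $H$ and the flux are well defined. The map $G$ is defined locally, up to volume preserving affine maps, and $(H,G)$ is locally an orientation preserving branched cover.

\smallskip\noindent\emph{Step 3: Removing the handles.}
Join $\Delta$ to $\mathcal R$ by a path in the $(n-1)$-skeleton of the chosen chain. For the outer reservoir use a path on which $|\Phi|\le5\delta$. By the choice of vertex values, a generic such path has its $H$-image in the interior of $H(\mathcal R)$.

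Extend both ends into $\mathcal R$, one of them through the glued sphere, and put the path in general position. This gives a path $\gamma_1$, on which we take $H$ to be constant near the ends. The fibers of $H$ in $\mathcal R$ remain connected after the small balls are removed. So there is a path $\gamma_2$ in $\mathcal R$, with the same endpoints, such that $H\circ\gamma_2=H\circ\gamma_1$. The union $\gamma$ of the two paths is a handle loop. By general position these loops are disjoint, $(H,G)$ is a local homeomorphism along them, and $G\circ\gamma$ is locally injective.

Thicken $G\circ\gamma$ to an abstract manifold $Z\cong S^1\times D^{m-1}$ carrying the volume form of $\R^m$. Then $(H,G)$ identifies a neighborhood of $\gamma$ with a neighborhood of the graph of $H\circ\gamma$ in $\R^k\times Z$. Let $G'\colon Z\to D^m$ be the quotient by the involution which exchanges $\gamma_1$ with $\gamma_2$ and reflects one normal coordinate. The graph is invariant under this involution. Hence $(H,G')$ is the map $\mathsf q$ of Lemma \ref{surgery} on a thin neighborhood of $\gamma$.

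The forms $dG$ and $dG'$ come from positive volume forms on $Z$. Their difference has a primitive of size $O(\dist(\cdot,\gamma))$. Multiply this primitive by a cut-off function which varies slowly in $\log\dist(\cdot,\gamma)$, and add its derivative to the flux. Up to a small error the new flux is a convex combination of $dG$ and $dG'$. The Jacobian thus stays positive, and the flux equals $dG'$ near $\gamma$. Now apply Lemma \ref{surgery} to $(H,G')$.

The primitive $\pm G_m\,dx'$ of the flux can be continued through these operations with the same local bounds, since $H^{m-1}(S^{n-1})=0$ and $H^m(D^2\times S^{n-2},\partial)=0$. By Lemma \ref{handles} we may transfer the result to the original domain. We obtain a finite type pair $(H,\theta)$, with $H$ piecewise linear, such that
\[
\kappa\lesssim1,\qquad w\approx a_j/\varrho,\qquad |H|\lesssim a_j,\qquad |\theta|\lesssim w^m\varrho .
\]
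Choose $C_1$ so that all changes take place within $C_1\delta/8$ of $\Gamma$.

\smallskip\noindent\emph{Step 4: Smoothing.}
Perturb $H$ so that it is injective on all $k$-faces of a finite type triangulation on which it is linear. Let $\Sigma$ be the $(k-1)$-skeleton, and use a regularized distance for $\sigma$.

The simplices which meet a ball $B(x,c\sigma(x))$ have a common face of dimension at least $k$. A right inverse of $DH$ tangent to this face is a right inverse throughout the ball. A partition of unity therefore gives a matrix field $B$, smooth at scale $\sigma$, with $|B|\lesssim1/w$ and $DH(y)B(x)=I$ whenever $|y-x|\le c\sigma(x)$, after decreasing $c$.

Let $H_\eta$ be the mollification of $H$ at scale $\eta\sigma$, and put $\psi=\mathrm{id}+B(H_\eta-H)$. For small $\eta$ we have $H\circ\psi=H_\eta$ and
\[
D\psi=I+B(DH_\eta-DH)+O(\eta),\qquad (DH_\eta-DH)B=O(\eta).
\]
So $D\psi$, and all convex combinations of its nearby values, are bounded and have determinant $1+O(\eta)$. Since $\psi$ moves points by $O(\eta\sigma)$, it is a bilipschitz homeomorphism. The pair $(H_\eta,\psi^*\theta)$ thus has bounded distortion.

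Beyond distance $C_1\delta/4$ this pair and its derivatives $DH$, $d\theta$ are as close to the standard ones as we please, provided that the rounding is fine and the perturbations are small. Interpolate to the standard pair before distance $C_1\delta/2$. Retain only the part of $\Sigma$ within $3C_1\delta/4$ of $\Gamma$.

It remains to improve $\theta$. Take a Lipschitz homotopy from the identity to a map $r$ which collapses a neighborhood of $\Sigma$ onto $\Sigma$, moving points by $O(\sigma)$. Replace $\theta$ by $r^*\theta$ plus the homotopy operator applied to $d\theta$. This does not change $d\theta$. As $\dim\Sigma<m-1$, it gives $|\theta|\lesssim w^m\sigma$.

Finally, average the pull-backs of $\theta$ under the maps $x\mapsto x+\eta'\sigma(x)z$ against a smooth kernel in $z$. This operation commutes with $d$. For $\eta'\ll\eta$ it preserves the lower bound on $J$, because $DH_\eta$ is almost constant at scale $\eta'\sigma$. The averaged form satisfies (3). Interpolate back to $\theta^\mu$ in the outer shell, where $\theta$ was already standard.
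\end{proof}

\subsection{Slow deformation to the standard pair}
For a $k\times n$ matrix $P$ and a constant $m$-form $Z$, write $P\wedge Z$ for the Jacobian of a pair with these derivatives. If $P$ has rank $k$, let $\mathsf V(P)$ be the unit volume form of $\ker P$, oriented so that $P\wedge\mathsf V(P)>0$.

\begin{lemma}\label{path}
There is $K_0=K_0(n)$ with the following property. Suppose that $|P|\le w$, $|Z|\le w^m$, $J=P\wedge Z>0$ and $\mu\gg w$. Let $E$ be a $k\times n$ matrix with orthonormal rows, orthogonal to $\Pi$ and to the rows of $P$ and $D\Phi$. Assume that $(P+SE)\wedge Z=J$ for all $k\times k$ matrices $S$.

Then there is a path $(P_t,Z_t)$, $0\le t\le T\approx\log(\mu/w)$, depending smoothly on the data, from $(P,Z)$ to $(P+P'+\mu D\Phi,\,Z+\mu^m\mathsf V(D\Phi))$, where $|P'|\le2w$. The matrices $P_t-P$ vanish on $\Pi$. With $w_t=we^t$, the weight along the path is comparable to $w_t$, and
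\[
|\dot P_t|\lesssim w_t,\quad|\dot Z_t|\lesssim w_t^m,\quad \kappa_t\le\max\{w^n/J,K_0\},\quad J_t\ge J+c|Z_t-Z|\,w_t^k .
\]
\end{lemma}

\begin{proof}
Put $S=wI-PP^{\top}/w$. First keep $Z$ fixed and move along $P+uSE$, $0\le u\le1$. The Jacobian is constant and the norm stays at most $w$. The final matrix $P_1$ has all its singular values in $[\sqrt3w/2,w]$.

Next keep $P_1$ fixed and move along $Z+uw^m\mathsf V(P_1)$, $0\le u\le C_2$. The Jacobian is at least $J+cuw^n$. Hence
\[
\kappa\le\frac{(1+u)^2}{J/w^n+cu}\le\max\Bigl\{\frac{w^n}J,\frac{2+C_2}c\Bigr\}.
\]

Then move to $P_2=P_1+wE$, and continue along $P_2+uD\Phi$, $0\le u\le\mu$. During these two stages use $Z_t=Z+(C_2w^m+u^m)\mathsf V(P_t)$, with $u=0$ in the first. The Gram matrix of $P_2+uD\Phi$ is at least $(w^2+(u-w)_+^2)I$. So the singular values of $P_t$ are comparable, with absolute constants. If $C_2$ is large, the added form dominates the contribution of $Z$, and the required estimates follow.

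Finally, interpolate linearly to $Z+\mu^m\mathsf V(D\Phi)$, which is a relatively small change. Reparametrize smoothly, using $\log(1+u/w)$ in the long stage.
\end{proof}

We now combine the two constructions. Let $\ell>0$ be a function on $\Gamma$, comparable to a constant on each ball $B_x=B(x,c_0\ell(x))$. Consider a \emph{background} pair $(\bar H,\bar\theta)$, whose invariants carry bars. Assume that, on each $B_x$ with $x\in\Gamma$, the weight $\bar w$ is comparable to a constant and
\begin{equation}\label{regular}
\bar\kappa\le K,\qquad |D^2\bar H|\lesssim\bar w/\ell,\qquad |D\,d\bar\theta|\lesssim\bar w^m/\ell .
\end{equation}
Let the \emph{amplitude} $A$ be a version of $\bar w\ell$ which is smooth at scale $\ell$, and assume that it is large. Put
\[
\eps=\frac{\log\log A}{\log A},\qquad a=(\log A)^{2L},\qquad R=A^{1/2}\delta,
\]
where $1/\delta$ is a smooth function between $\bar w$ and $(1+\eps)\bar w$. Thus $\tau_*=(\log A)^{-2}$. Enlarge $K_0$ so that $K_0\ge2K_1$. We call $\{\dist(\cdot,\Gamma)\le C_1\delta\}$ the \emph{zone}.

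\begin{lemma}\label{layer}
There is a perturbation $(H',\theta')$, supported within distance $R$ of $\Gamma$, with a singular set $\Sigma$ in the zone and a function $0\le\lambda\lesssim1$, as follows. Let $w,J,\kappa$ belong to the perturbed pair, and let $\sigma=\dist(\cdot,\Sigma)$.
\begin{enumerate}
\item $\kappa\le(1+C\eps)\max\{\bar\kappa,K_0\}$ and $J\ge(1-C\eps)\bar J+c\lambda J$.
\item $|DH'|+\sigma|D^2H'|\lesssim w$ and $\sigma^{-1}|\theta'|+|D\theta'|+\sigma|D^2\theta'|\lesssim(\lambda+\eps)w^m$.
\item The functions $w$ and $\lambda+\eps$ are comparable to constants on the balls $B(z,\sigma(z)/2)$. Moreover $w\lesssim a\bar w$. Within distance $3R$ of $\Gamma$ we have $w\sigma\lesssim A^{1/2}$, and outside the zone $w\sigma\gtrsim a$.
\item In the zone, $w\approx a\delta^{-1}\hat\tau^{L-1}\gtrsim\bar w\log^2A$. Where $\tau\le2\tau_*$, both $|H'|$ and $w\sigma$ are bounded.
\end{enumerate}
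\end{lemma}

\begin{proof}
Let $(P,Z)$ be a smooth approximation of $(D\bar H,d\bar\theta)$ along $\Pi$, with relative error $O(\eps)$. We need a field $E$ satisfying the hypotheses of Lemma \ref{path} up to errors $O(\eps)$. Choose its rows in turn, among the $\nu$-directions other than those of $\Phi$. Each row must be almost orthogonal to a list of vector fields whose length depends only on $k$. The list contains the rows of $P$, the previous rows of $E$, and the contractions of $*Z$ with any $k-1$ of these, all normalized by powers of $\bar w$.

Triangulate $\Pi$ so that these fields oscillate by at most $\eps$ on each simplex. At the barycenter of a simplex, choose a unit vector orthogonal to the values of the fields at its vertices and to the vectors chosen for its proper faces. This is possible because $n$ is large and $\dim\Pi=k+3$. The affine interpolation on the barycentric subdivision has norm at least $(k+4)^{-1/2}$. Normalize and mollify it. All the data are now smooth at scale $\eps^C\ell$, which is much larger than $R/\eps$.

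Apply Lemma \ref{path} at each point of $\Pi$ near $\Gamma$, with $w=1/\delta$ and $\mu=a/\delta$. Let $r$ be a regularized distance to $\Gamma$. Choose $t=t(x)$, as a function of $\log r$, decreasing from $T$ at distance $2C_1\delta$ to $0$ at distance $R$. Since $T\lesssim\log\log A$ and $\log(R/\delta)\approx\log A$, we can arrange that $|D^jt|\lesssim\eps r^{-j}$ for $j=1,2$.

Every coordinate $m$-form $dx_I$ contains a $\nu$-coordinate. Let $\mathcal I$ be the linear map which takes $dx_I$ to its primitive $\pm x_l\,dx_{I\setminus\{l\}}$, where $l=\max I$. Put
\[
H'=(P_t-P)\nu,\qquad\theta'=\mathcal I(Z_t-Z),\qquad\lambda=|Z_t-Z|/w_t^m .
\]
As $|\nu|\lesssim r$, the derivatives of the perturbed pair equal $(P_t,Z_t)$ up to relative errors $O(\eps)$. Outside the zone the assertions now follow from Lemma \ref{path}.

Within distance $2C_1\delta$ of $\Gamma$ we have $(H',\theta')=(P'\nu+H^\mu,\theta^\mu)$. Replace $(H^\mu,\theta^\mu)$ by the pair of Proposition \ref{plateau}, and put $\lambda=1$ in the zone. The weight of that pair is at least $c\bar w\log^2A$. The background and $P'\nu$ are therefore negligible, and the remaining assertions follow.
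\end{proof}

\section{The global pair}\label{s:global}

\subsection{Boards}
For each $I\subset\{1,\dots,n\}$ with $|I|=m-1$ we construct a tree in $\R^I$. Choose distinct numbers $\gamma_I\in(0,1)$ with odd numerators and with a common power of two as denominator. In each dyadic cube of side $2^j$, $j\in\Z$, mark the point whose coordinates lie in $2^j(\Z+\gamma_I)$. Join it to the marked point of the parent cube by changing one coordinate at a time, in a fixed order.

These paths merge in pairs at planar T-junctions. Orient the edges towards larger cubes. Each edge $e$ has an associated box $Q_e\subset\R^I$, the union of the cubes whose paths use it. To the midpoint of each edge starting at a marked point attach a short perpendicular \emph{twig}, of length $c2^j$. The \emph{board} $\mathcal B_I\subset\R^n$ is the product of this tree with $\R^{I^c}$. Points of the edges and twigs just described have \emph{level} $\ell=2^j$.

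At a point of level $2^j$, all but at most two of the $I$-coordinates lie in $2^j(\Z+\gamma_I)$ or in $2^{j+1}(\Z+\gamma_I)$. For $j'\ge j$ and $(I,j)\ne(I',j')$, the sets $2^j(\Z+\gamma_I)$ and $2^{j'}(\Z+\gamma_{I'})$ are at distance at least $c2^j$. Any two index sets have many elements in common. It follows that there is $c_1>0$ with these properties.
\begin{itemize}
\item If $x$ and $x'$ lie on boards, $\ell(x)\le\ell(x')$ and $|x-x'|<c_1\ell(x)$, then they lie on the same board, over equal or adjacent edges.
\item $|x|\ge c_1\ell(x)$ for all points $x$ of the boards.
\end{itemize}

Fix $c_0\ll c_1$. Thicken each board, to radius $10c_0\ell$, to an abstract flat manifold in which the board lies in the plane $\Pi$ of the first $k+3$ coordinates. This manifold immerses into $\R^n$. The immersion is rigid near the junctions and rotates the normal directions along each edge. It is isometric along the board and smooth at scale $\ell$. Within distance $R$ of the board it is an isometry up to errors $O(R/\ell)$, which are absorbed by $\eps$. We apply Section \ref{s:local} in these coordinates.

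\subsection{The recursion}
Start with the standard pair of weight one on $\R^n$, and fix a large number $A_0$. The \emph{background} of a point $x$ of a board is this pair plus the perturbations attached to the parts of the boards of level at least $16\ell(x)$. Call $x$ \emph{active} if $\bar w(x)\ell(x)\ge A_0$ and the ball $2B_x$ misses the singular sets of these perturbations. Let $\Gamma$ be the closure of the set of active points, and attach to it the perturbation of Lemma \ref{layer}.

Since $R\ll\ell$, perturbations of level near the threshold $16\ell(x)$ do not meet $2B_x$. So neighboring points of a board have the same background. The recursion is well founded. Indeed, the choices at $x$ depend only on points $x'$ of larger level with $|x-x'|\lesssim c_0\ell(x')$, and such points have $\ell(x')\lesssim|x|$.

The \emph{layers} at $z\in\R^n$ are the perturbations for which $z$ is within distance $3R$ of $\Gamma$. By the separation of the boards their levels decrease rapidly, $\ell_{t+1}\lesssim R_t\ll\ell_t$. We index them from coarse to fine, and write $w_t$ and $J_t$ for the invariants after adding the first $t$ layers. Let $(H,\theta)$ be the sum of the initial pair and all perturbations.

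\begin{lemma}\label{global}
If $A_0$ is large, then all backgrounds satisfy \eqref{regular} with $K=2K_0$. The sum defining $(H,\theta)$ is locally finite, its distortion is at most $2K_0$, and its weight $w$ is temperate. At every point,
\begin{equation}\label{chain}
A_{t+1}\lesssim A_t^{1/2},\qquad w_t\lesssim w_{t'}\ \ (t\le t'),\qquad\sum_t(\lambda_t+\eps_t)w_t\lesssim w ,
\end{equation}
with constants independent of $A_0$.
\end{lemma}

\begin{proof}
We argue by induction along the recursion. At an active point in layer $t$ we have $\ell_{t+1}\lesssim\sigma_t$. So Lemma \ref{layer}(3) gives $A_{t+1}\lesssim w_t\sigma_t\lesssim A_t^{1/2}$. Hence $\sum\eps_t$ and $\sum1/\log A_t$ are as small as we please when $A_0$ is large.

By Lemma \ref{layer}(1), the distortion never exceeds $K_0\prod(1+C\eps_t)\le2K_0$, and thus $w_t\approx J_t^{1/n}$. The numbers $\tilde J_t=J_t/\prod_{i\le t}(1-C\eps_i)$ satisfy $\tilde J_t-\tilde J_{t-1}\ge c\lambda_t\tilde J_t$. Taking $n$th roots and telescoping proves the rest of \eqref{chain}.

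On the ball $B_x$ of an active point, the last layer of the background has $\sigma\gtrsim\ell(x)$. The values of $\sigma$ for the earlier layers increase geometrically. Summing the bounds in Lemma \ref{layer}(2) gives \eqref{regular}. The earlier layers are almost constant on $B_x$, so the weight is comparable to a constant there.

A layer multiplies the weight by at most $C(\log A_t)^{2L}$. All layers from the $t$th onwards therefore multiply it by $O(A_t)$. On a compact set the first level is bounded, and hence so is the weight. The levels of the layers are then bounded below, which proves local finiteness.

To prove \eqref{temperate}, put $d=|x_1-x_2|$. Let $t$ be the last layer at $x_2$ with $\ell_t\ge Cd$, or $t=0$ if there is none. Its background weight is comparable at the two points. We claim that
\[
w_t(x_2)\lesssim w_t(x_1)\bigl(1+w_t(x_1)d\bigr)^C .
\]
If $x_1$ is in the zone, this follows from Lemma \ref{layer}(4), because $\delta\hat\tau$ is Lipschitz and $w_t\delta\hat\tau\gtrsim1$. Otherwise either $d\le\sigma(x_1)/2$ or $w_t(x_1)d\gtrsim a$, and it follows from Lemma \ref{layer}(3). The finer layers at $x_2$ contribute a factor $O(A_{t+1})$, and $A_{t+1}\lesssim w_t(x_2)d$. Since $w_t(x_1)\lesssim w(x_1)$, we obtain \eqref{temperate}.
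\end{proof}

\section{Proof of the main theorem}\label{s:proof}

Let $X=(\R^n,w|dx|)$, with $w$ from Lemma \ref{global}. We construct a map $f$ satisfying the hypotheses of Theorem \ref{criterion}, after a small change of $H$. The integer $N$ of Section \ref{s:local} will depend only on the maps of Lemma \ref{families}. It determines $L$, $C_1$ and $K_0$, and $A_0$ is chosen last.

\subsection{Functions on the boards}
Decompose each perturbation $\theta'$ by a Whitney partition of unity for the complement of its singular set, using cubes $Q$ of side much smaller than $\sigma$. Let $w_Q$ be the weight on $Q$ just after adding this layer. The resulting \emph{pieces} $\theta_Q$ satisfy $|D\theta_Q|\lesssim\alpha_Q$, where $\alpha_Q=(\lambda+\eps)w_Q^m$. Count the initial form as one more piece, with $Q=\R^n$ and $\alpha_Q=w_Q=1$. By \eqref{chain},
\begin{equation}\label{pieces}
\sum_{Q\,:\,z\in3Q}\alpha_Qw_Q^{1-m}\lesssim w(z).
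\end{equation}
The same estimate holds for each background. Let $\ell_Q$ be a power of two comparable to $C_3A_0/w_Q$, where $C_3$ is a large constant. Discard the piece if $\ell_Q$ exceeds a small multiple $c\operatorname{side}(Q)$ of the side of $Q$.

Consider a component $\phi\,dx_I$ of a remaining piece, and write $x=(y,x_I)$. On the edges of $\mathcal B_I$ with levels between $\ell_Q$ and $c\operatorname{side}(Q)$ place the functions
\[
F_e(y)=\int_{Q_e}\phi(y,x_I)\,dx_I .
\]
At the bottom, on the edge leaving a marked point of level $\ell_Q$, place $F_e$ on the twig and on the part of the edge after the twig. At the top, let $F_e$ decrease linearly to zero along the last edge, away from its junctions. The initial piece has no top.

Sum over all pieces. We obtain a function $F$ on the edges and twigs of each board. At every junction its outgoing value is the sum of the two incoming values.

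All points $x$ used by a piece are active. Indeed, the layer of $Q$ belongs to the background of $x$, so $\bar w(x)\ell(x)\gtrsim C_3A_0$. The singular sets of this layer and of the coarser ones miss $2B_x$, by the choice of $Q$. A finer layer in the background has its singular set within distance $O(1/w_Q)\ll\ell_Q$ of its own board. That board is at distance at least $c_1\ell(x)$ from $x$.

From \eqref{pieces} we get
\begin{equation}\label{gradient}
\delta|\nabla F|\lesssim A^{m-1}\ \text{ on edges},\qquad\delta|\nabla F|\lesssim A_0^{m-1}\ \text{ on twigs}.
\end{equation}
Define the \emph{height} $h=2m\log_2A$ on the edges, and let it decrease linearly to zero along each twig. Let $2^{h_0}$ be the bound for twigs in \eqref{gradient}. Then $\delta|\nabla F|\le2^h$ on the edges, and on the twigs wherever $h\ge h_0$. The functions $h$ and $\log\delta$ vary very little over distances of order $\delta$. We take them to be independent of the tree coordinate that close to a junction or a tip.

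\subsection{Maps near the boards}
We attach to each layer a Lipschitz function $u$ with values in $\R^k$, supported in its zone. The functions are defined by the same recursion as before, and will satisfy $|Du|\lesssim\bar w\log A$. Let $\hat H$ be $H$ plus all the functions $u$. For a given layer, let $\hat H_0$ be the corresponding sum over its background.

By Lemma \ref{layer}(4) and \eqref{chain}, the functions $u$ change the derivative by a relative amount $O(\sum1/\log A_t)$. So $|D\hat H_0|\le2/\delta$, and the pair $(\hat H,\theta)$ has Jacobian at least $cw^n$.

Consider a tube of radius comparable to $\delta$ around a board, contained in its $\delta$-neighborhood. Decompose it into products with $D^{m-2}$ along the edges and twigs, and products with $D^{m-1}$ at the junctions and tips. Let $z$ be the transversal coordinate divided by the radius. On these parts use the families $g\circ\Omega_e$, $g\circ\Omega_v$ and $\Omega_c$ of Lemma \ref{families}, with the values of $F$, $z$ and $h$. Evaluate them at $\hat H_0(x)\bmod\Z^k$.

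By Lemma \ref{families}(1) this defines a continuous map. It lifts to a map $v$ into $Y$ which equals $\hat H_0\in\R^k$ outside the tube and wherever the values of $F$ vanish.

Where $h\ge h_0$, Lemma \ref{families}(2) shows that locally $v=\tilde g\circ\tilde s^i\circ v_0$. Here $|i-h|\le2$, the map $v_0$ is $(C/\delta)$-Lipschitz, $|p\circ\tilde g\circ v_0-\hat H_0|\le C$, and $C$ depends only on the fixed families. Choose $N$ so large that the $v_0$-image of a ball containing a simplex of $\mathcal D$ and all its neighbors is small compared with the cylinder in $\K$.

If this image meets the twisted part of the cylinder, then $v$ maps the ball into $\R^k$. Otherwise $\tilde s^i$ acts on the image as the identity or as translation by $i\mathbf e$, and $v$ is $(C/\delta)$-Lipschitz on the ball. Where $h\le h_0+3$, the map $v$ is $(C(A_0)/\delta)$-Lipschitz in any case.

Call a simplex of $\mathcal D$ \emph{flat} if $v$ maps it into $\R^k$. The non-flat simplices on which the translation occurs are at distance at least $c\delta$ from the other non-flat simplices, as long as $h\ge h_0$. Let $\chi$ be a $(C/\delta)$-Lipschitz cut-off function, supported within $2\delta$ of $\Gamma$, which equals one on the former and zero on the latter. Put $u=(h-h_0-1)_+\chi\,\mathbf e$. This has the promised derivative bound. From now on constants may depend on $A_0$. On all non-flat simplices we have
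\begin{equation}\label{position}
|p\circ v-\hat H_0-u|\lesssim1 .
\end{equation}

\subsection{Compression onto the plateaus}
Since $Y$ is simply connected and has a cocompact group of isometries, a bounded homotopy takes $v$ to a map $v'$ which sends the $1$-skeleton of $\mathcal D$ into $\R^k$. We choose the homotopy stationary on the flat simplices and uniformly Lipschitz at scale $\delta$ on the others.

Each simplex of the barycentric subdivision is the join of its parts in $\{\tau=0\}$ and $\{\tau=1\}$. Let $\pi$ be the map which replaces the join coordinate $\tau$ by $\min\{1,\tau/\tau_*\}$. It preserves the simplices of $\mathcal D$, and $|D\pi|\lesssim1/\tau_*$. Throughout the zone $w\gtrsim1/(\delta\tau_*)$. Hence $v'\circ\pi$ is Lipschitz in the metric of $X$ on and near the non-flat simplices.

Let $\mathcal E$ be the closure of the set where $v'\circ\pi\notin\R^k$. It is contained in $\{\tau\le\tau_*\}$. By Lemma \ref{layer}(4), no finer perturbation meets $\{\tau\le2\tau_*\}$, because an active point has $w\sigma\gtrsim A_0$ with respect to every layer of its background. Thus the sets $\mathcal E$ of different layers are uniformly separated in $X$. Moreover $|H'|\lesssim1$ on $\mathcal E$, so \eqref{position} shows that $p\circ v'\circ\pi-\hat H$ is bounded there.

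This difference is therefore a bounded Lipschitz function on the union of the sets $\mathcal E$. Extend it to a bounded Lipschitz function $\rho\colon X\to\R^k$, and define
\[
f=v'\circ\pi\ \text{ on each }\mathcal E,\qquad f=\hat H+\rho\in\R^k\subset Y\ \text{ elsewhere}.
\]
The map $f\colon X\to Y$ is Lipschitz, and $p\circ f-\hat H$ is bounded.

\subsection{The flux}
The form $\varpi$ vanishes on $M_-$. So $f^*\varpi$ is the sum of the forms $(v'\circ\pi)^*\varpi$, and only the tips of the twigs contribute to $v^*\varpi$. By Lemma \ref{families}(3) and the two homotopies above,
\begin{equation}\label{emission}
f^*\varpi=q\sum_{\text{twigs}}dF\wedge\mathsf b_\delta+d\xi_0 .
\end{equation}
Here $\mathsf b_\delta$ is a closed $(m-1)$-form of width $\delta$, dual to the plane $\R^{I^c}\times\{\text{tip}\}$. The sign of $q$ is the same for all twigs of a board, and we choose the sign convention for $F$ so that $q>0$.

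Each layer contributes to $\xi_0$ a form supported in its zone, of Euclidean size $O((\delta\tau_*)^{1-m})$. The numbers $1/(\delta\tau_*)$ increase geometrically along nested zones, and they are $O(w)$. Thus $\xi_0$ is bounded in $X$.

We compare the sum in \eqref{emission} with $d\theta$, one piece at a time. Let $\phi\,dx_I$ be a component of $\theta_Q$, and let $Q_e$ be a cube of side $\ell_Q$. Let $\mathsf b_e$ be a smooth bump form of integral one in $Q_e$. For each $y$, solve
\[
d_{x_I}\xi_e=\phi\,dx_I-F_e\,\mathsf b_e
\]
on $Q_e$, with zero boundary values, by a fixed linear operator of norm $O(\ell_Q)$ on $L^\infty$. Then $d(\phi\,dx_I)-\sum_edF_e\wedge\mathsf b_e$ is the derivative of $-\sum_ed_y\xi_e$. This primitive has size $O(\alpha_Q\ell_Q)$.

Next, on the support of $F_e$ we have $\mathsf b_e-\mathsf b_\delta=d\xi_e'$. If $r$ is the distance to the plane of the tip, then $\xi_e'$ is supported where $r\lesssim\ell_Q$, and $|\xi_e'|\lesssim(r+\delta)^{2-m}$. Lemma \ref{layer} and \eqref{chain} give $(r+\delta)w\gtrsim1$ there. Hence
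\[
|dF_e\wedge\xi_e'|\lesssim\alpha_Q\ell_Q^{m-1}w^{m-2}.
\]
Finally, a discarded piece is itself of size $O(\alpha_Q\ell_Q)$.

Recall that $\ell_Q\approx1/w_Q$ and $w_Q\lesssim w$. In the norm of $X$, each of these three primitives is therefore $O(\alpha_Qw_Q^{1-m}/w)$. They are supported in $3Q$, so their sum is bounded by \eqref{pieces}. We conclude that
\begin{equation}\label{flux}
f^*\varpi=q\,d\theta+d\xi,\qquad\xi\text{ bounded in }X.
\end{equation}

\begin{proof}[Proof of Theorems \ref{example} and \ref{main}]
The weight $w$ is temperate by Lemma \ref{global}. By \eqref{flux}, the map $f$ and the pair $(\hat H,\theta)$ satisfy the hypotheses of Theorem \ref{criterion}. So $M$ is quasiregularly elliptic. Together with \eqref{infinite}, this proves Theorem \ref{example}. Since $n-4>n-5$, Theorem \ref{obstruction} shows that $M$ is not BLD-elliptic.
\end{proof}

\end{document}
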